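\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\hn}{\hat\nu}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Dil}{\mathsf{D}}
\newcommand{\Tr}{\mathsf{T}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\osc}{osc}

\title[Sharp regularity for Weierstrass-type functions]{Sharp regularity conditions for the dimension of lifted Gibbs measures, with application to Weierstrass-type functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\tau$ be an expanding interval map with full branches and let $\lambda$ be a piecewise $C^1$ weight with $1/\tau'<\lambda<1$. We ask how regular $g$ has to be for
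\[
W(x)=\sum_{n=0}^\infty \lambda(x)\lambda(\tau x)\cdots\lambda(\tau^{n-1}x)\,g(\tau^n x)
\]
to have the expected dimensions, assuming only a non-degeneracy condition. If $\lambda$ is not cohomologous to a piecewise constant function, a H\"older condition on $g$ suffices: every Gibbs measure $\nu$ lifts to a measure of Lyapunov dimension on the graph, and the Hausdorff dimension of the graph is the zero of Bedford's pressure function. For all other weights $C^1$ suffices, while a modulus of continuity $\omega$ suffices for the lift of $\nu$ if and only if $\nu$ is absolutely continuous and $\int_0^1 dt/\omega(t)=\infty$. In particular, the Ren--Shen dichotomy for $\sum\lambda^n g(b^nx)$ holds for log-Lipschitz $g$ and fails in H\"older classes of exponent arbitrarily close to $1$. For non-linear $\tau$ it can fail with Lipschitz $g$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation and earlier results}

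Divide $[0,1]$ into intervals $I_0,\dots,I_{\ell-1}$, $\ell\ge2$, numbered from left to right. A function is \emph{piecewise} of some class if its restriction to each $I_i$ extends to a function of that class on $\overline{I_i}$. Inequalities are meant to hold for these extensions. Let $\tau$ be piecewise $C^{1+}$ (that is, with H\"older derivative), with $\tau'>1$ and with every branch mapping $\overline{I_i}$ onto $[0,1]$. Let $\rho_i$ be the inverse branches. Let $\lambda$ be piecewise $C^1$ with $1/\tau'<\lambda<1$. We study
\[
W(x):=\sum_{n=0}^\infty\lambda^n(x)\,g(\tau^nx),\qquad \lambda^n(x):=\lambda(x)\cdots\lambda(\tau^{n-1}x).
\]
The expected dimension of the graph is the zero $s=s(\tau,\lambda)\in(1,2)$ of the pressure $P((1-s)\log\tau'+\log\lambda)$. Let $\nu_{\tau,\lambda}$ be the equilibrium state of this potential. For a Gibbs measure $\nu$ of a H\"older potential, with entropy $h$, put $\chi_\tau:=\int\log\tau'\,d\nu$ and $\chi_\lambda:=-\int\log\lambda\,d\nu$. The expected dimension of its lift $\mu:=(\mathrm{Id},W)_*\nu$ is the Lyapunov dimension
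\[
d(\nu):=\min\Big\{1+\frac{h-\chi_\lambda}{\chi_\tau},\ \frac{h}{\chi_\lambda}\Big\}.
\]

For smooth data on the circle, Bedford \cite{Be} showed that $W$ is differentiable or its graph has box dimension $s$; see also \cite{KMY}. Such oscillation results need only a H\"older condition on $g$, see Hu and Lau \cite{HL}. The Hausdorff dimension is harder. Following Ledrappier \cite{Le} and Bara\'nski, B\'ar\'any and Romanowska \cite{BBR}, Otani \cite[Theorems 2 and 3]{Ot} proved $\dim_H\mu=d(\nu)$ and $\dim_H\graph W=s$ for piecewise $C^{1+}$ data, under the hypothesis that the random strong stable slope $\Theta(\cdot,x)$ has a distribution of dimension one. Some hypothesis is needed, by the Pisot examples of Przytycki and Urba\'nski \cite{PU}, in which $g$ is a step function.

In the \emph{classical case}, $\tau(x)=bx\bmod1$ with constant $\lambda$ and periodic $g$, we have $s=2+\log_b\lambda$. Here Shen \cite{Sh} settled $g=\cos2\pi x$, and B\'ar\'any, Hochman and Rapaport \cite{BHR} settled the Takagi functions. Ren and Shen \cite{RS} proved for analytic $g$ that $W$ is analytic or $\dim_H\graph W=s$, and Liu \cite{Li} extended this to real $b>1$. The closest work to the present note is that of Li, Pan, Tong and Xu \cite[Theorems B, C, F]{LPTX}. They obtain the expected dimension for $C^{1+}$ dominated surface repellers whose strong direction depends on the past, and for Bernoulli measures on such horseshoes. They deduce the Ren--Shen dichotomy for $g\in C^r$, $r>1$. All these results use the slopes of the strong fibres. We consider functions $g$ for which slopes need not exist, and locate the point at which the formulas fail.

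\subsection{Main results}

Throughout, we fix any $\beta\in(0,1)$ with
\begin{equation}\label{eq:beta}
\lambda\cdot(\tau')^\beta>1,
\end{equation}
and assume that $g$ is piecewise $C^\beta$. Every $\beta$ close to $1$ satisfies \eqref{eq:beta}. A \emph{modulus} is a function $\omega:(0,1]\to(0,\infty)$ such that $\omega(t)/t$ is non-increasing and $\omega(t)/t^\beta$ is non-decreasing. The class $C^\omega$ consists of the $g$ with $|g(x)-g(y)|\le C\omega(|x-y|)$. We call $\omega$ \emph{Osgood} if
\[
\int_0^1\frac{dt}{\omega(t)}=\infty .
\]
For example, for $a\ge0$ and $C$ large, $t\log^a(C/t)$ is a modulus, and it is Osgood exactly when $a\le1$.

\begin{definition}
The weight $\lambda$ is \emph{flat} if $\lambda\varphi/(\varphi\circ\tau)$ is piecewise constant for some positive $\varphi\in C^1[0,1]$. The function $W$ is \emph{reducible} if there are $\varphi,\psi\in C^\beta[0,1]$, $\varphi>0$, and constants $a_i,c_i$ such that $V=\varphi W+\psi$ satisfies $V\circ\rho_i=a_iV+c_i$ for all $i$, off a countable set. Otherwise $W$ is \emph{irreducible}.
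\end{definition}

Reducible functions are thus those which come from step functions $\lambda$ and $g$, as in \cite{PU}, by a change of coordinates. \emph{If $W$ is continuous, or if $\lambda$ is not flat, then $W$ is reducible only in the trivial case $W\in C^\beta[0,1]$.} In that case $W$ is $C^\omega$ or $C^1$ whenever $g$ is piecewise so. See Proposition \ref{prop:red}.

\begin{theorem}[Dimension formula]\label{thm:measure}
Let $\nu$ be a Gibbs measure and let $W$ be irreducible. Assume one of the following.
\begin{itemize}
\item[(A)] $\lambda$ is not flat.
\item[(B)] $g$ is piecewise $C^1$.
\item[(C)] $\nu$ is absolutely continuous and $g$ is piecewise $C^\omega$ for an Osgood modulus $\omega$.
\end{itemize}
Then $\mu$ is exact dimensional and $\dim_H\mu=d(\nu)$.
\end{theorem}

\begin{theorem}\label{thm:graph}
If $W$ is irreducible and one of {\rm(A), (B), (C)} holds for $\nu=\nu_{\tau,\lambda}$, then
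\[
\dim_H\graph W=\dim_B\graph W=s(\tau,\lambda).
\]
\end{theorem}

\begin{proof}
For $\nu_{\tau,\lambda}$ we have $h=(s-1)\chi_\tau+\chi_\lambda$, so $d(\nu_{\tau,\lambda})=s$. By Theorem \ref{thm:measure} the graph carries a measure of dimension $s$. The upper bound is Proposition \ref{prop:box}.
\end{proof}

The conditions are sharp for every pair $(\tau,\lambda)$. Note that $h/\chi_\tau=\dim_H\nu$ is the trivial lower bound for $\dim_H\mu$, and that it is less than $d(\nu)$.

\begin{theorem}[Sharpness]\label{thm:sharp}
Let $\lambda$ be flat.
\begin{itemize}
\item[(i)] Let $\nu$ be a Gibbs measure and $\omega$ a modulus. Suppose that $\nu$ is singular or that $\omega$ is not Osgood. For every $\varepsilon>0$ there is $g\in C^\omega[0,1]$ such that the upper pointwise dimension of $\mu$ is at most $h/\chi_\tau+\varepsilon$ almost everywhere.
\item[(ii)] There is $g\in C^\beta[0,1]$ with $\dim_H\graph W<\dim_B\graph W=s(\tau,\lambda)$. If $\nu_{\tau,\lambda}$ is singular, then $g$ can be taken Lipschitz.
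\end{itemize}
In both cases $g(0)=g(1)=0$, and $W$ is continuous and irreducible.
\end{theorem}

Hence $\dim_H\mu=d(\nu)$ holds for all irreducible $W$ with $g\in C^\omega$ \emph{if and only if} either $\lambda$ is not flat, or $\nu$ is absolutely continuous and $\omega$ is Osgood. The following table shows whether $\dim_H\graph W=s$ for all irreducible $W$ with $g$ in a given class.
\begin{center}
\begin{tabular}{l|cccc}
 & $C^\beta$ & Osgood & Lipschitz & $C^1$\\\hline
$\lambda$ not flat & yes & yes & yes & yes\\
$\lambda$ flat, $\nu_{\tau,\lambda}$ absolutely continuous & no & yes & yes & yes\\
$\lambda$ flat, $\nu_{\tau,\lambda}$ singular & no & no & no & yes
\end{tabular}
\end{center}
The first row contains $\tau=2x\bmod1$ with any weight such that $\lambda(\frac13)\lambda(\frac23)\ne\lambda(0)\lambda(1)$. The second contains the classical case. The third contains every constant weight over a map $\tau$ with different derivatives at two fixed points.

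\begin{remark}
Theorems \ref{thm:measure} and \ref{thm:graph} contain \cite[Theorems 2 and 3]{Ot}. Indeed, (B) holds there. If $W$ is reducible, then by Proposition \ref{prop:red} the strong stable fibre through $(x,W(x))$ does not depend on the past, so $\Theta(\cdot,x)$ is constant and Otani's hypothesis fails. Case (B) is close to \cite{LPTX}; it removes the H\"older condition on $g'$ and $\lambda'$ and allows all Gibbs measures. The main new points are (A), (C) and Theorem \ref{thm:sharp}.
\end{remark}

\begin{remark}
Two questions are not settled here. We do not treat discontinuous reducible $W$, which is a problem about overlaps of similarities of the line. Also, in the second row of the table we prove Osgood's condition necessary for the lift of $\nu_{\tau,\lambda}$ to have dimension $s$, but not for the graph itself. For moduli such as $t\log^2(C/t)$ the dimension of the graph remains open.
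\end{remark}

Theorem \ref{thm:measure} is proved in Sections \ref{sec:LY} and \ref{sec:drift}, and Theorem \ref{thm:sharp} in Section \ref{sec:ex}.

\section{Preliminaries}

We use the following notation.
\begin{itemize}
\item $C,c$ are positive constants which may change from line to line, and $a\asymp b$ means $ca\le b\le Ca$. Balls are written $B_r(y)$, and $|\cdot|$ denotes Lebesgue measure or the length of a word.
\item A point $x$ is identified with its code $x_1x_2\dots\in\Sigma:=\{0,\dots,\ell-1\}^{\mathbb N}$, and $[x]_n:=x_1\dots x_n$. The countably many points with two codes are doubled, so that $W$ is continuous on $\Sigma$. The classes $C^\beta,C^\omega,C^1$ always refer to the interval.
\item For a word $w=w_1\dots w_n$ put $\rho_w:=\rho_{w_1}\circ\dots\circ\rho_{w_n}$, $I_w:=\rho_w[0,1]$, $\Lambda_w(x):=\lambda^n(\rho_wx)$ and $\Lambda_w:=\Lambda_w(0)$.
\end{itemize}
By bounded distortion and \eqref{eq:beta} there is $\kappa\in(0,1)$ with
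\begin{equation}\label{eq:dist}
\rho_w'\asymp|I_w|,\qquad \Lambda_w(x)\asymp\Lambda_w,\qquad |I_w|^\beta\le C\kappa^{|w|}\Lambda_w .
\end{equation}
Condition \eqref{eq:beta} is used only through \eqref{eq:dist}. In particular $\chi_\lambda<\beta\chi_\tau$.

\subsection{The invertible extension and Gibbs measures}

Let $\Sigma^-$ be the space of left-infinite sequences, called \emph{pasts}. Appending a word $w$ to $\xi\in\Sigma^-$ gives the past $\xi w$. On $\Sigma^-\times\Sigma$ we have the shift $B(\xi,x):=(\xi x_1,\tau x)$. Let $\hn$ be the $B$-invariant extension of $\nu$, let $\nu^-$ be its marginal on $\Sigma^-$, and let $\nu_\xi$ be the conditional law of $x$ given $\xi$.

We use the following standard facts \cite{Bo}, \cite[Section 2]{Ot}. The measure $\hn$ is mixing and has full support. We have $\nu_\xi\asymp\nu$ uniformly in $\xi$, and $\nu(I_w\cap\tau^{-|w|}E)\asymp\nu(I_w)\nu(E)$. Under $\nu_\xi(\,\cdot\mid I_w)$ the point $\tau^{|w|}x$ has law $\nu_{\xi w}$. Finally, $\nu$ is either singular or equal to the equilibrium state $\nu_0$ of $-\log\tau'$. The density of $\nu_0$ is $\asymp1$, and $\nu_0$ has $h=\chi_\tau$.

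\subsection{Strong stable fibres}

For a word $v$ let $Q_v(x):=(W(\rho_vx)-W(\rho_v0))/\Lambda_v$.

\begin{proposition}\label{prop:q}
Let $g$ be piecewise $C^\omega$. There are functions
\[
q_\xi=\Phi_\xi\cdot(W+\Gamma_\xi),\qquad\xi\in\Sigma^-,
\]
with $\|q_{\xi v}-Q_v\|_\infty\le C\kappa^{|v|}$ for all $\xi$ and $v$. The $\Phi_\xi$ are bounded in $C^1[0,1]$, with $\Phi_\xi\asymp1$ and $\Phi_\xi(0)=1$. The $\Gamma_\xi$ are bounded in $C^\omega[0,1]$, and are $C^1$ if $g$ is piecewise $C^1$. Both depend continuously on $\xi$ in the uniform norm. Moreover
\begin{equation}\label{eq:q}
q_\xi(\rho_wx)=q_\xi(\rho_w0)+A(\xi,w)\,q_{\xi w}(x),\qquad A(\xi,w):=\Phi_\xi(\rho_w0)\Lambda_w ,
\end{equation}
and $A(\xi,vw)=A(\xi,v)A(\xi v,w)$.
\end{proposition}

\begin{proof}
Let $v^k$ be the word formed by the last $k$ symbols of $\xi$. Write $\rho^k:=\rho_{v^k}$ and $\Phi_k(x):=\Lambda_{v^k}(x)/\Lambda_{v^k}$. The function $\log(\Phi_k/\Phi_{k-1})=\log\lambda\circ\rho^k-\log\lambda(\rho^k0)$ has $C^1$ norm $O(\kappa^k)$. So $\Phi_k$ converges in $C^1$ to a limit $\Phi_\xi$. The equation $W=g+\lambda\cdot W\circ\tau$ gives
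\[
\frac{Q_{v^k}}{\Phi_k}-\frac{Q_{v^{k-1}}}{\Phi_{k-1}}
=\frac{g\circ\rho^k-g(\rho^k0)+\big(\lambda\circ\rho^k-\lambda(\rho^k0)\big)W(\rho^{k-1}0)}{\Lambda_{v^k}\Phi_k}.
\]
Since $\omega(at)\le a^\beta\omega(t)$ for $a\le1$, the right side has $C^\omega$ norm $O(\kappa^k)$ by \eqref{eq:dist}. The same bound holds in $C^1$ if $g$ is piecewise $C^1$. Let $\Gamma_\xi$ be $-W(0)$ plus the sum of these terms over $k\ge1$. Then $q_\xi=\lim Q_{v^k}$ at the stated rate. The last two identities follow from this and from $A(\xi,w)=\lim\Lambda_{v^kw}/\Lambda_{v^k}$.
\end{proof}

For $C^{1+}$ data the level curves of $(x,y)\mapsto\Phi_\xi(x)(y+\Gamma_\xi(x))$ are the strong stable fibres of \cite{Le,Ot}, and $q_\xi$ is, up to an additive constant, the projection of the graph along them. Here these curves are in general only H\"older continuous. Since the $Q_w$ are uniformly bounded,
\begin{equation}\label{eq:osc}
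\osc_{I_w}W\le C\Lambda_w .
\end{equation}

\begin{proposition}\label{prop:red}
\begin{itemize}
\item[(a)] If $W\in C^\beta$, then every $q_\xi$ vanishes. If some $q_\xi$ is constant, then $W=-\Gamma_\xi\in C^\beta$.
\item[(b)] $W$ is reducible if and only if $q_\xi$ does not depend on $\xi$. If $W$ is reducible and $W\notin C^\beta$, then $\Phi_\xi$ does not depend on $\xi$, and $W$ is not continuous on $[0,1]$.
\item[(c)] If $\Phi_\xi$ does not depend on $\xi$, then $\lambda$ is flat.
\end{itemize}
\end{proposition}

\begin{proof}
Part (a) follows from \eqref{eq:dist} and $q_\xi(0)=0$. Part (c) follows from the identity $A(\xi,i)\Phi_{\xi i}=(\lambda\Phi_\xi)\circ\rho_i$.

If $q_\xi$ does not depend on $\xi$, then \eqref{eq:q} shows that $W$ is reducible, with $V=q_\xi$. Conversely, let $W$ be reducible. By (a) we may assume $W\notin C^\beta$. The equations for $V\circ\rho_i$ and $W\circ\rho_i$ show that $((\lambda\varphi)\circ\rho_i-a_i\varphi)W\in C^\beta$. If the coefficient were non-zero somewhere, $W$ would be $C^\beta$ on some $I_w$. It would then be $C^\beta$ on $[0,1]$, because $W\circ\rho_w-\Lambda_w(\cdot)W\in C^\beta$. So the coefficient vanishes, and $\Lambda_w(x)=a_w\varphi(x)/\varphi(\rho_wx)$ with $a_w:=\prod_j a_{w_j}$. Using \eqref{eq:dist} we get $\Phi_\xi=\varphi/\varphi(0)$ and $q_\xi=(V-V(0))/\varphi(0)$ for every $\xi$.

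Suppose in addition that $W$ is continuous on $[0,1]$. The increment of $V$ over $I_w$ is $a_w(V(1)-V(0))$. For each $n$, the increments with $|w|=n$ add up to $V(1)-V(0)$. But $\sum_{|w|=n}a_w\ge c\kappa^{-n}$ by \eqref{eq:dist}. So all increments vanish, $V$ is constant and $W\in C^\beta$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:box}
We have $\overline{\dim}_B\graph W\le s$. If $W$ is continuous on $[0,1]$ and irreducible, then $\dim_B\graph W=s$.
\end{proposition}

\begin{proof}
Partition $[0,1]$ into cylinders $I_w$ of length $\asymp r$. By \eqref{eq:osc} the graph over $I_w$ is covered by $C\Lambda_w/r$ squares of side $r$. The Gibbs property $\nu_{\tau,\lambda}(I_w)\asymp|I_w|^{s-1}\Lambda_w$ gives $\sum\Lambda_w/r\asymp r^{-s}$. If $W$ is irreducible, then $\inf_\xi\osc q_\xi>0$ by compactness, so $\osc_{I_w}W\ge c\Lambda_w$ for long words. For continuous $W$, at least $c\Lambda_w/r$ squares are then needed over $I_w$.
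\end{proof}

\section{Ledrappier--Young theory with H\"older fibres}\label{sec:LY}

In this section and the next, $\nu$ is a Gibbs measure and $W$ is irreducible. Our conventions are as follows.
\begin{itemize}
\item For $z=(\xi,x)$ put $Y(z):=q_\xi(x)$ and $A_n(z):=A(\xi,[x]_n)\asymp\lambda^n(x)$.
\item $m_\xi$ is the law of $Y$ under $\nu_\xi$, and $\nu_z$ is the conditional measure of $\nu_\xi$ on the level set of $q_\xi$ through $x$.
\item $\Dil_am$ and $\Tr_um$ are the images of a measure $m$ under $y\mapsto ay$ and $y\mapsto y+u$. We write $m\propto m'$ for equality up to a positive factor.
\item $f(y):=\max\{1-|y|,0\}$ and $\fl{y}_t:=\lfloor e^ty\rfloor$. Entropy with respect to $\nu_\xi$ is written $H_\xi$.
\end{itemize}

\subsection{Leafwise measures}

Put
\[
m^0_z:=\Tr_{-Y(z)}m_\xi,\qquad m^k_z:=\Dil_{1/A_k(B^{-k}z)}\,m^0_{B^{-k}z}.
\]
Thus $m^k_z$ is the projected measure at time $-k$, centred at our point and written in the units of time $0$. By \eqref{eq:q},
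\begin{equation}\label{eq:mk}
\Dil_{A_n(z)}m^{n+k}_{B^nz}=m^k_z,\qquad m^k_{(\xi,x')}=\Tr_{q_\xi(x)-q_\xi(x')}\,m^k_{(\xi,x)} .
\end{equation}

\begin{proposition}\label{prop:leaf}
\begin{itemize}
\item[(a)] For $\hn$-a.e.\ $z$, the measures $m^k_z/m^k_z(f)$ converge vaguely to a Radon measure $\fm_z$ whose support contains $0$.
\item[(b)] There is $\delta\in[0,1]$ such that $-t^{-1}\log m_\xi(B_{e^{-t}}(Y))\to\delta$ in $L^1(\hn)$.
\item[(c)] If $\delta<1$, then for a.e.\ $z$ there is no $u\ne0$ with $\Tr_u\fm_z\propto\fm_z$.
\end{itemize}
\end{proposition}

\begin{proof}
The function $a:=-\log A_1\circ B^{-1}$ is continuous and depends only on $\xi$. Its sums $S_k:=\sum_{j<k}a\circ B^{-j}=-\log A_k\circ B^{-k}$ are positive for large $k$, so $a$ is cohomologous to a positive continuous function of $\xi$. Multiplying $q_\xi$ by a positive continuous factor $c(\xi)$ adds a coboundary to $a$, dilates $m^k_z$ by $c(\xi)$, and does not affect the assertions. So in this proof we may assume $a>0$.

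Let $\Psi_t$ be the special flow over $B^{-1}$ with roof $a$. It acts on points $p=(z,\zeta)$ with $0\le\zeta<a(\xi)$, and it is ergodic for the normalised measure $d\hn\,d\zeta$. For $t\ge0$ write
\[
\Psi_tp=(z',\zeta'),\qquad z'=(\xi',x')=B^{-k}z,\qquad \zeta'=\zeta+t-S_k .
\]
Then $\Dil_{e^{t-\zeta'}}m^0_{z'}=\Dil_{e^{-\zeta}}m^k_z$.

(a) Let $U$ be uniform on $[-R,R]$ and independent of $p$. Let $\mathcal G_t$ be the $\sigma$-algebra generated by $\xi'$, $\zeta'$ and $Y(z')-e^{\zeta'-t}U$. These $\sigma$-algebras decrease in $t$. Indeed, $(\xi',\zeta')$ determines its own later values, and the third variable is transformed by the affine maps \eqref{eq:q}, which depend only on $\xi'$ and the number of steps.

Given $(\xi',\zeta')$, the variable $Y(z')$ has law $m_{\xi'}$ and is independent of $U$. Hence the conditional law of $U$ given $\mathcal G_t$ is the normalised restriction of $\Tr_U\Dil_{e^{-\zeta}}m^k_z$ to $[-R,R]$. By the reverse martingale theorem it converges weakly, almost surely, as $t\to\infty$ along the rationals. Every $k$ occurs for some rational $t$. The limit is the conditional law of $U$ given $\bigcap\mathcal G_t$, so its support contains $U$ almost surely. By Fubini's theorem, for a.e.\ $p$ and every $R\in\mathbb N$ all this holds for some $U\in[-1,1]$. This gives (a).

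(b) Put $G(z,t):=(\Dil_{e^t}m^0_z)(f)$. This is non-increasing in $t$, and it lies between $\frac12m_\xi(B_{e^{-t}/2}(Y))$ and $m_\xi(B_{e^{-t}}(Y))$. Let
\[
\phi_t(p):=\log\frac{G(z',t-\zeta'-1)}{G(z',t-\zeta')}
=\log\frac{(\Dil_{e^{-\zeta-1}}m^k_z)(f)}{(\Dil_{e^{-\zeta}}m^k_z)(f)}\ \ge0 .
\]
By (a), $\phi_t$ converges a.e.\ to the same expression $\phi_\infty$ formed with $\fm_z$. For every probability measure $m$ on $\R$ we have $\int m(B_{er}(y))/m(B_{r/2}(y))\,dm(y)\le C$, as one sees by cutting $\R$ into intervals of length $r/2$. So $\int e^{\phi_t}\le C$, and $\phi_t\to\phi_\infty$ in $L^1$. By the ergodic theorem,
\[
\frac1T\int_0^T\log\frac{G(z,t-\zeta-1)}{G(z,t-\zeta)}\,dt=\frac1T\int_0^T\phi_t(\Psi_{-t}p)\,dt\longrightarrow\delta:=\int\phi_\infty\quad\text{in }L^1 .
\]
The left side telescopes, and monotonicity gives $-T^{-1}\log G(z,T)\to\delta$ in $L^1$. Since $Y$ is a bounded real variable, $\delta\le1$.

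(c) The set of $u$ with $\Tr_u\fm_z\propto\fm_z$ is a closed subgroup of $\R$. By \eqref{eq:mk}, passing from $z$ to $B^nz$ dilates it by $1/A_n(z)\to\infty$. By Poincar\'e recurrence it is almost never infinite cyclic. By ergodicity it is a.e.\ trivial or a.e.\ $\R$. In the second case $\fm_z\propto e^{\gamma(z)y}dy$ with $\gamma(B^nz)=A_n(z)\gamma(z)\to0$, and recurrence gives $\gamma=0$. Then $\phi_\infty=1$, so $\delta=1$.
\end{proof}

\subsection{Entropy and conditional measures}

\begin{proposition}\label{prop:ent}
For each constant $\chi\ge\chi_\lambda$ we have, with errors measured in $L^1(\nu^-)$,
\begin{gather*}
H_\xi(\fl Y_t)=\delta t+o(t),\qquad H_\xi(\fl Y_{\chi n}\mid[x]_n)=\delta(\chi-\chi_\lambda)n+o(n),\\
H_\xi([x]_n\mid\fl Y_{\chi n})=(h-\delta\chi_\lambda)n+o(n).
\end{gather*}
In particular $\delta\chi_\lambda\le h$.
\end{proposition}

\begin{proof}
We have $H_\xi(\fl Y_t)=-\int\log m_\xi(B_{e^{-t}}(y))\,dm_\xi(y)+O(1)$, which gives the first formula. By \eqref{eq:q}, $H_\xi(\fl Y_t\mid[x]_n)$ is, up to $O(1)$, the $\nu_\xi$-average of $H_{\xi[x]_n}(\fl Y_{t+\log A_n})$. Here $\xi[x]_n$ has law $\nu^-$, and $\log A_n=-\chi_\lambda n+o(n)$ in $L^1$. Changing $t$ by $t'$ changes $H_\xi(\fl Y_t)$ by at most $|t'|+O(1)$. This gives the second formula. The third follows from the chain rule and $H_\xi([x]_n)=hn+o(n)$.
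\end{proof}

\begin{proposition}\label{prop:atoms}
Almost every $m_\xi$ has no atoms. If $\delta\chi_\lambda<h$, then $\nu_z(\{x\})=0$ for a.e.\ $z=(\xi,x)$.
\end{proposition}

\begin{proof}
No $q_\xi$ is constant. By compactness there is $N$ such that each $q_\xi$ has disjoint images on some two cylinders of generation $N$. By \eqref{eq:q}, $m_\xi$ is a convex combination of affine images of the $m_{\xi w}$, $|w|=N$, with weights at least $c>0$. So the essential supremum $\alpha$ of the masses of atoms satisfies $\alpha\le(1-c)\alpha$, and $\alpha=0$.

Now put $\alpha(z):=\nu_z(\{x\})$. Conditioning on $(\xi,Y,x_1)$ is the same as conditioning on $(\xi x_1,Y\circ B)$. Hence $\alpha(z)=\nu_z(I_{x_1})\,\alpha(Bz)\le\alpha(Bz)$, and $\alpha$ is a.e.\ constant. If it is positive, then $\nu_z(I_{x_1})=1$, so $x_1$ is a.e.\ a function of $(\xi,Y)$. By Lusin's theorem, $\xi$ and any approximation of $Y$ within $Ce^{-n}$ then determine $x_1$ outside a set of measure $o(1)$. For $\chi$ large and all $k<n$, the data $(\xi,[x]_k,\fl Y_{\chi n})$ determine $Y\circ B^k$ within $Ce^{-n}$. The chain rule and Fano's inequality give $\int H_\xi([x]_n\mid\fl Y_{\chi n})\,d\nu^-=o(n)$. Thus $h=\delta\chi_\lambda$.
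\end{proof}

\subsection{Dimension of the lifted measure}

Straightening a H\"older foliation need not preserve dimension, so we cannot use the formula of \cite[Theorem 1]{Ot}. Instead we compare $W$ with $q_\xi$ on one block of scales at a time. This is in the spirit of local entropy averages \cite{HS}; a similar argument for constant $\lambda$ and $g\in C^1$ is \cite[Theorem 3.1]{Li}.

\begin{proposition}\label{prop:dim}
At $\mu$-a.e.\ point, the lower pointwise dimension of $\mu$ is at least $\delta+(h-\delta\chi_\lambda)/\chi_\tau$, and the upper pointwise dimension is at most $d(\nu)$.
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$. Let $X(n_0)$ be the set of $x$ such that, for all $n\ge n_0$, the numbers
\[
-\tfrac1n\log\nu(I_{[x]_n}),\qquad-\tfrac1n\log|I_{[x]_n}|,\qquad-\tfrac1n\log\Lambda_{[x]_n}
\]
are within $\varepsilon$ of $h$, $\chi_\tau$ and $\chi_\lambda$, respectively. Then $\nu(X(n_0))\to1$ as $n_0\to\infty$. By \eqref{eq:osc}, the graph over $X(n_0)$ is covered by $e^{n(h+\varepsilon)}$ rectangles of width $e^{-n(\chi_\tau-\varepsilon)}$ and height $Ce^{-n(\chi_\lambda-\varepsilon)}$. Covering these by squares of either side length shows that its upper box dimension is at most $d(\nu)+O(\varepsilon)$. The upper box dimension of a set bounds the upper pointwise dimension at almost all of its points. This proves the upper bound.

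For the lower bound, let $N$ be large and put $\vartheta:=\min\{1,e^{-N(\delta\chi_\lambda-3\varepsilon)}\}$. Call a pair $(\xi,w)$ with $|w|=N$ \emph{good} if
\[
\Lambda_w\le e^{-N(\chi_\lambda-\varepsilon)}\quad\text{and}\quad m_\xi\big(B_{e^{-N(\chi_\lambda-2\varepsilon)}}(q_\xi(\rho_w0))\big)\le\vartheta .
\]
By Proposition \ref{prop:leaf}(b), $(\xi,[x]_N)$ is good with probability greater than $1-\varepsilon$. Fix a typical $\xi$. Write $[x]_{(j+1)N}=vw$ with $|w|=N$. We say that block $j$ of $x$ is good if $(\xi v,w)$ is good. We say that it \emph{hits} $y\in\R$ if $|W(\rho_{vw}0)-y|\le(C+1)\Lambda_{vw}$, with $C$ from \eqref{eq:osc}.

Fix $v$ and $y$, with $j$ large. If the block is good and hits $y$, then by Proposition \ref{prop:q} the set $q_{\xi v}(I_w)$ lies within $Ce^{-N(\chi_\lambda-\varepsilon)}$ of $(y-W(\rho_v0))/\Lambda_v$. So all these sets lie in the ball attached to any one of these good words $w$. Hence
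\begin{equation}\label{eq:block}
\nu_\xi\big(\text{block $j$ is good and hits $y$}\ \big|\ [x]_{jN}=v\big)\le\vartheta .
\end{equation}

Let $X$ be the set of $x\in X(n_0)$ having at most $\varepsilon n$ bad blocks among the first $n$, for all $n\ge n_0$. By the ergodic theorem for $B^N$, $\nu(X)\to1$ as $n_0\to\infty$. For small $r$ put
\[
j_1:=\Big\lfloor\frac{\log(1/r)}{N(\chi_\tau+\varepsilon)}\Big\rfloor,\qquad j_2:=\Big\lfloor\frac{\log(1/r)}{N(\chi_\lambda+\varepsilon)}\Big\rfloor .
\]
The cylinders of generation $j_1N$ that meet $X$ have length at least $r$. If $x\in X$ and $|W(x)-y|\le r$, then all blocks $j\in[j_1,j_2)$ hit $y$. Sum over the possible sets of good blocks and apply \eqref{eq:block} repeatedly. For every point $(x_0,y)$ this gives
\[
\nu\{x\in X:|x-x_0|\le r,\ |W(x)-y|\le r\}\le Ce^{-j_1N(h-\varepsilon)}\,2^{j_2}\,\vartheta^{\,j_2-j_1-\varepsilon j_2}.
\]
For $N$ large the right side is at most $r^{\delta+(h-\delta\chi_\lambda)/\chi_\tau-O(\varepsilon)}$. The Besicovitch density theorem transfers this bound to $\mu$ at almost every point over $X$.
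\end{proof}

\section{A drift lemma}\label{sec:drift}

\subsection{Outline of the proof of Theorem \ref{thm:measure}}

The next lemma takes the place of Ledrappier's lemma in \cite{Le,Ot}.

\begin{lemma}\label{lem:key}
Under {\rm(A), (B)} or {\rm(C)}, either $\delta=1$ or $\delta\chi_\lambda=h$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
In both cases of Lemma \ref{lem:key}, the lower bound in Proposition \ref{prop:dim} is at least $d(\nu)$.
\end{proof}

For the rest of the section assume $\delta<1$. We compare the projections along two pasts $\xi$ and $\eta$, as is done by additive combinatorics in \cite{LPTX}. By Proposition \ref{prop:q},
\begin{equation}\label{eq:two}
q_\eta=\Phi\,q_\xi+\Delta,\qquad\Phi:=\Phi_\eta/\Phi_\xi,\qquad\Delta:=\Phi_\eta\cdot(\Gamma_\eta-\Gamma_\xi).
\end{equation}
We first show that a displacement between the two projections would make some $\fm_z$ translation invariant. This is the exponential drift idea of Benoist and Quint \cite{BQ} and Eskin and Mirzakhani \cite{EM}. It has been used with leafwise measures in smooth dynamics in \cite{BRH,CS}, among others. We then produce such a displacement, from $\Phi$ or from $\Delta$.

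By Proposition \ref{prop:red}(c), (A) implies that $\Phi_\xi$ depends on $\xi$. So Lemma \ref{lem:key} follows from Propositions \ref{prop:AB} and \ref{prop:C} below.

\subsection{Comparison of two pasts}

Let $n_r(x):=\min\{n:\lambda^n(x)\le r\}$.

\begin{lemma}[Drift lemma]\label{lem:drift}
For every $\varepsilon>0$ there is a compact set $\Omega$ with $\hn(\Omega)>1-\varepsilon$ such that, for all $\theta,R>0$, there is $n_0$ with the following property. Let $r\le1/n_0$ and $[x]_{n_0}=[x']_{n_0}$, and suppose that
\[
B^{n_r(x)}(\xi,x),\quad B^{n_r(x)}(\eta,x),\quad B^{n_r(x')}(\xi,x'),\quad B^{n_r(x')}(\eta,x')
\]
all lie in $\Omega$. Put $u:=(q_\xi(x)-q_\xi(x'))/r$ and $v:=(q_\eta(x)-q_\eta(x'))/r$. If $|u|,|v|\le R$, then $|v-\Phi(x)u|\le\theta$.
\end{lemma}

\begin{proof}
By Lusin's theorem, choose $\Omega$ on which Proposition \ref{prop:leaf}(a) and (c) hold and $z\mapsto\fm_z$ is vaguely continuous. Let $z,z'$ be the first and third of the four points. Put $a:=A_{n_r(x)}(\xi,x)/r\asymp1$ and $a':=A_{n_r(x')}(\xi,x')/r\asymp1$. Letting $k\to\infty$ in \eqref{eq:mk} gives
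\begin{equation}\label{eq:drift}
\Dil_{a'}\fm_{z'}\propto\Tr_u\Dil_a\fm_z .
\end{equation}
The corresponding relation holds for $\eta$.

Suppose that the lemma fails, and take counterexamples with $n_0\to\infty$. Along a subsequence $z,z',a,a',u,v$ converge; we use the same letters for the limits. We may also assume $\Phi(x)\to\varphi>0$, so that $\Phi(x')\to\varphi$ and $v\ne\varphi u$. The first two points have the same future and share their last $n_r(x)\to\infty$ past symbols, so they have the same limit. The same is true of the other two. Moreover $A(\eta,w)/A(\xi,w)=\Phi(\rho_w0)$.

Proportionality passes to non-zero vague limits. So the limits satisfy both \eqref{eq:drift} and $\Dil_{\varphi a'}\fm_{z'}\propto\Tr_v\Dil_{\varphi a}\fm_z$. Hence $\Tr_{v/\varphi}\Dil_a\fm_z\propto\Tr_u\Dil_a\fm_z$. As $z\in\Omega$, this forces $v=\varphi u$, a contradiction.
\end{proof}

From now on $(\xi,x)$ has law $\hn$, the past $\eta$ is independent with law $\nu^-$, and $Y':=q_\eta(x)$. The entropy $H$ and the mutual information $I$ are conditional on $(\xi,\eta)$ and averaged. We use freely the following form of Fano's inequality. If a variable with $e^{O(n)}$ values is determined by another up to $e^{o(n)}$ choices, outside an event of probability $o(1)$, then its conditional entropy is $o(n)$.

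\begin{proposition}\label{prop:det}
$H(\fl{Y'}_t\mid\fl Y_t)=o(t)$.
\end{proposition}

\begin{proof}
Take $\varepsilon$ and $\Omega$ as in Lemma \ref{lem:drift}. For given $z$ and $r$, only boundedly many $n$ satisfy $n_r(B^{-n}z)=n$, because $\lambda^n(B^{-n}z)$ decreases geometrically in $n$. By invariance, $\hn\{z:B^{n_r(x)}z\notin\Omega\}\le C\varepsilon$. The law of $(\eta,x)$ is $\asymp\hn$. So, outside an event of probability $C\varepsilon$, both $B^{n_r(x)}(\xi,x)$ and $B^{n_r(x)}(\eta,x)$ lie in $\Omega$.

Fix $k\in\mathbb N$ and apply the lemma with $\theta=e^{-k}$, $R=1$ and $r=e^{-t}$, for $t$ large. Take two points $x,x'$ outside the exceptional event with the same $[x]_{n_0}$, $\fl Y_{t+k}$ and $\fl{Y'}_t$. They have $|u|\le e^{-k}$ and $|v|\le1$, hence $|v|\le Ce^{-k}$. Therefore
\[
H\big(\fl{Y'}_{t+k}\ \big|\ [x]_{n_0},\fl Y_{t+k},\fl{Y'}_t\big)\le C+C\varepsilon k,
\]
with $C$ independent of $\varepsilon$ and $k$. Summing over multiples $t$ of $k$ gives
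\[
\limsup_{t\to\infty}t^{-1}H(\fl{Y'}_t\mid\fl Y_t)\le C/k+C\varepsilon .\qedhere
\]
\end{proof}

\subsection{Non-flat weights and $C^1$ generators}

\begin{proposition}\label{prop:AB}
If $\Phi_\xi$ depends on $\xi$, or if $g$ is piecewise $C^1$, then $\delta\chi_\lambda=h$.
\end{proposition}

\begin{proof}
Put $F:=\Phi$ if $\Phi_\xi$ depends on $\xi$, and $F:=\Delta=q_\eta-q_\xi$ otherwise. In both cases $F\in C^1[0,1]$. It is non-constant for a non-empty open set of pairs $(\xi,\eta)$; in the second case this is Proposition \ref{prop:red}(b). We claim that, for some $C_1\ge1$,
\begin{equation}\label{eq:F}
H(\fl{F(x)}_t\mid\fl Y_{C_1t})=o(t).
\end{equation}
In the second case $F(x)=Y'-Y$, and \eqref{eq:F} follows from Proposition \ref{prop:det}.

Now let $F=\Phi$. We eliminate the rough term $\Delta$ from \eqref{eq:two} by sampling twice. Choose $\gamma>0$ with $\chi:=\chi_\lambda+2\gamma<\beta\chi_\tau$. Put $w:=[x]_n$. Let $\tilde x$ be a conditionally independent copy of $x$ given $(\xi,\eta,w)$, with projections $\tilde Y$ and $\tilde Y'$.

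By \eqref{eq:q} and Proposition \ref{prop:atoms}, the law of $(Y-\tilde Y)/A(\xi,w)$ does not depend on $n$, has bounded support, and has no atom at $0$. So $n^{-1}\log|Y-\tilde Y|\to-\chi_\lambda$ in probability. With probability tending to $1$, both $\Phi$ and $\Delta$ oscillate by at most $C|I_w|^\beta\le e^{-\chi n}$ on $I_w$, and then
\[
\Phi(\rho_w0)=\frac{Y'-\tilde Y'}{Y-\tilde Y}+O(e^{-\gamma n}).
\]
This remains true if the four projections are changed by $e^{-\chi n}$. Put
\[
V:=\fl{\Phi(\rho_w0)}_{\gamma n},\qquad Z:=(\fl Y_{\chi n},\fl{\tilde Y}_{\chi n}),\qquad Z_0:=\fl Y_{\chi_\lambda n}.
\]
Proposition \ref{prop:det}, applied to $x$ and to $\tilde x$, gives $H(V\mid Z)=o(n)$. By Proposition \ref{prop:ent},
\begin{align*}
H(Z\mid Z_0)&\le H(\fl{\tilde Y}_{\chi_\lambda n}\mid Z_0)+2H(\fl Y_{\chi n}\mid\fl Y_{\chi_\lambda n})=4\delta\gamma n+o(n),\\
H(Z\mid w,Z_0)&\ge2H(\fl Y_{\chi n}\mid w)-H(Z_0\mid w)=4\delta\gamma n+o(n).
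\end{align*}
So $I(w;Z\mid Z_0)=o(n)$. As $V$ is a function of $w$, we get $H(V\mid Z_0)\le H(V\mid Z)+I(w;Z\mid Z_0)=o(n)$. This proves \eqref{eq:F}.

There are a word $u$, a constant $c>0$ and a set $\mathcal U$ of pairs of positive measure such that $|F'|\ge c$ on $I_u$ for $(\xi,\eta)\in\mathcal U$. Put $t:=n\max\log\tau'$. For such pairs and $x\in I_u$, the value $\fl{F(x)}_t$ determines $[\tau^{|u|}x]_n$ up to boundedly many choices. On $I_u$, $Y$ is an affine function of $q_{\xi u}(\tau^{|u|}x)$ with slope $\asymp\Lambda_u$. Conditioning \eqref{eq:F} on $(\xi,\eta)\in\mathcal U$ and $x\in I_u$ therefore gives
\[
\int_{\mathcal U}H_{\xi u}([x]_n\mid\fl Y_{C_1t})\,d(\nu^-\otimes\nu^-)=o(n).
\]
By the last formula of Proposition \ref{prop:ent}, $h-\delta\chi_\lambda=0$.
\end{proof}

\subsection{The Osgood case}

Assume now that (C) holds and that $\Phi_\xi$ does not depend on $\xi$. Then $\Delta=q_\eta-q_\xi$ may be locally constant almost everywhere. The points where it varies at a small scale then form a set of small measure, which might avoid $\Omega$. Osgood's condition says that these measures have an infinite sum, and the next lemma shows that this is enough.

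\begin{lemma}\label{lem:stop}
Let $T:\Sigma^-\times\Sigma\to\{0,1,\dots\}$ be measurable. Suppose that each event $\{T>j\}$ is determined by $(\xi,[x]_j)$, and that $\int T\,d\nu_\xi\le K$ for a.e.\ $\xi$. Then for every measurable set $E$,
\[
\int\#\{0\le j<T(z):B^jz\in E\}\,d\hn(z)\le K\sqrt{2\hn(E)} .
\]
\end{lemma}

\begin{proof}
Put $E_j:=\{T\circ B^{-j}>j\}$ and $N:=\sum_{j\ge0}1_{E_j}$. The left side equals $\int_EN\,d\hn$. The function $N$ depends only on $\xi$, and $\int N=\int T\le K$. Since $E_j\cap E_{j+k}\subset B^j(\{T>j\}\cap E_k)$,
\[
\int N^2\le2\sum_{j,k\ge0}\hn(\{T>j\}\cap E_k)=2\int TN\le2K\int N\le2K^2 .
\]
Now apply the Cauchy--Schwarz inequality.
\end{proof}

We have $\Delta(0)=0$, and exchanging $\xi$ and $\eta$ changes the sign of $\Delta$. By irreducibility there is $c_0>0$ such that $\mathcal U:=\{(\xi,\eta):\max\Delta\ge c_0\}$ has positive measure. For $(\xi,\eta)\in\mathcal U$ let $\Delta^*(x):=\max_{[0,x]}\Delta$. Let $\sigma$ be the probability measure with distribution function $\Delta^*/\Delta^*(1)$. Then $\sigma(J)\le C\omega(|J|)$ for all intervals $J$. Put
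\[
M(w):=\frac{\sigma(I_w)}{|I_w|},\qquad T_\infty(x):=\inf\{n:M([x]_n)<\tfrac12\},\qquad r_n(x):=\sigma(I_{[x]_n}).
\]
Call $w$ \emph{$k$-regular} if $M(wv)\ge M(w)/2$ for all words $v$ of length $k$.

\begin{proposition}\label{prop:record}
The following hold, with constants uniform over $\mathcal U$.
\begin{itemize}
\item[(a)] $\int_0^1T_\infty\,dx=\infty$.
\item[(b)] There is $L\in\mathbb N$ such that, if $n\ge1$, $T_\infty(x)>Ln$ and $r=r_n(x)$, then
\[
n_r(x)\le Ln\qquad\text{and}\qquad0\le\Delta^*(x)-\Delta(x)\le Ce^{-n}r .
\]
\item[(c)] The sum of $|I_w|$ over all $w$ that have $M(w)\ge\frac12$ and are not $k$-regular is at most $C_k$.
\item[(d)] Given $x$ and $j$, at most $C$ integers $n$ have $[x]_n$ $k$-regular and $n_{r_n(x)}(x)=j$. Here $C$ does not depend on $k\ge1$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) The set $\{T_\infty\le n\}$ is a disjoint union of cylinders with $M<\frac12$, so $\sigma\{T_\infty>n\}\ge\frac12$. Cylinders of generation $n$ have length at least $t_n:=(\max\tau')^{-n}$, so they satisfy $M\le C\omega(t_n)/t_n$. Hence $|\{T_\infty>n\}|\ge ct_n/\omega(t_n)$. The sum of these numbers diverges, since $\omega$ is Osgood.

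(b) We have $r\ge t_n/2$, which gives the first bound for large $L$. The interval $I_{[x]_{Ln}}$ has positive $\sigma$-measure, so it contains a point where $\Delta=\Delta^*$. Both functions are $\beta$-H\"older. So $\Delta^*(x)-\Delta(x)\le C|I_{[x]_{Ln}}|^\beta\le Ce^{-n}t_n$ for large $L$.

(c) The sequence $M_n:=M([x]_n)$ is a martingale for Lebesgue measure. Let $w$ be one of the words in question, with $|w|=n$. On $I_w$ the ratio $M_{n+k}/M_n$ has mean $1$, and it is less than $\frac12$ with probability at least $c_k$. Since $2\sqrt y=1+y-(1-\sqrt y)^2$, we get $\int_{I_w}(\sqrt{M_n}-\sqrt{M_{n+k}})\ge c_k'|I_w|$. For all other words this integral is non-negative. The sum over all words telescopes and is at most $k$.

(d) The equation $n_{r_n(x)}(x)=j$ forces $r_n(x)\asymp\lambda^j(x)$, and $r_n(x)$ is non-increasing in $n$. If $w=[x]_n$ is $k$-regular, averaging gives $M(wi)\ge M(w)/2$ for every symbol $i$. Hence $r_{n+1}(x)\le(1-c)r_n(x)$ with $c$ independent of $k$.
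\end{proof}

\begin{proposition}\label{prop:C}
If {\rm(C)} holds and $\Phi_\xi$ does not depend on $\xi$, then $\delta<1$ is impossible.
\end{proposition}

\begin{proof}
\emph{Choice of constants.} The $\nu_\xi$ have densities $\asymp1$. So there is $c_1>0$ such that $S\subset I_w$ and $|S|\ge|I_w|/(4L)$ imply $\nu_{\xi w}(\tau^{|w|}S)\ge c_1$. Let $\varepsilon>0$ be small and take $\Omega$ from Lemma \ref{lem:drift}. We have $h=\chi_\tau>\delta\chi_\lambda$. By Proposition \ref{prop:atoms} there is $\varepsilon'>0$ such that
\[
\Omega':=\{z=(\xi,x):\nu_z(B_{\varepsilon'}(x))<c_1\}
\]
has measure greater than $1-\varepsilon$. Choose $k$ so that every subinterval of $[0,1]$ of length $\varepsilon'$ contains a cylinder of generation $k$. Then choose $n_1$ large, and finally $K$ large.

\emph{Choice of two pasts.} For $(\xi,\eta)\in\mathcal U$ put $T:=\min\{T_\infty,N(\xi,\eta)\}$, where $N(\xi,\eta)$ is the least integer for which $\int T\,dx\ge K$. It exists by Proposition \ref{prop:record}(a), and $\int T\,dx\le K+1$. Off $\mathcal U$ put $T:=0$. Call $j$ \emph{bad} for $x$ if $B^j(\xi,x)$ or $B^j(\eta,x)$ lies outside $\Omega\cap\Omega'$. Apply Lemma \ref{lem:stop} once with $\eta$ fixed and once with $\xi$ fixed, and integrate. We obtain a typical pair $(\xi,\eta)\in\mathcal U$, fixed from now on, with
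\begin{equation}\label{eq:bad}
\int_0^1\#\{j<T(x):j\text{ is bad for }x\}\,dx\le C\sqrt\varepsilon\,K .
\end{equation}
Here $C$ does not depend on $\varepsilon$, $k$, $n_1$ or $K$.

\emph{Choice of a cylinder.} Give the pairs $(n,x)$ the product of counting measure and Lebesgue measure. Call $(n,x)$ \emph{admissible} if $n\ge n_1$, $Ln<T(x)$, the word $[x]_n$ is $k$-regular, and neither $n$ nor $n_{r_n(x)}(x)$ is bad for $x$. By Proposition \ref{prop:record}(b)--(d) and \eqref{eq:bad}, the admissible pairs have measure at least
\[
K/L-n_1-C_k-C\sqrt\varepsilon\,K\ \ge\ K/(2L).
\]
They lie in $\{(n,x):n<T(x)\}$, which is a disjoint union of sets $\{|w|\}\times I_w$ and has measure at most $2K$. So there is a word $w$, of length $n\ge n_1$, for which
\[
S:=\{x\in I_w:(n,x)\text{ is admissible}\}
\]
satisfies $|S|\ge|I_w|/(4L)$.

\emph{Choice of two points.} Since $\nu_{\xi w}(\tau^nS)\ge c_1$, the conditional measure on some level set of $q_{\xi w}$ gives mass at least $c_1$ to $\tau^nS$. For $x\in S$ we have $(\xi w,\tau^nx)\in\Omega'$. Hence there are $x,x'\in S$ with
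\[
q_\xi(x)=q_\xi(x')\qquad\text{and}\qquad|\tau^nx-\tau^nx'|>\varepsilon' .
\]
Put $r:=\sigma(I_w)$. Between $x$ and $x'$ lies a cylinder of generation $n+k$. As $w$ is $k$-regular, there is $\theta=\theta(k)>0$ with $3\theta r\le|\Delta^*(x)-\Delta^*(x')|\le Cr$. For $n_1$ large, Proposition \ref{prop:record}(b) gives
\[
2\theta r\le|\Delta(x)-\Delta(x')|=|q_\eta(x)-q_\eta(x')|\le Cr .
\]
By admissibility, the four points of Lemma \ref{lem:drift} lie in $\Omega$. Also $[x]_{n_1}=[x']_{n_1}$, and $r\le C\omega(|I_w|)$ is small when $n_1$ is large. So the lemma applies with $u=0$ and $2\theta\le|v|\le C$. It gives $|v|\le\theta$, a contradiction.
\end{proof}

\section{Counterexamples}\label{sec:ex}

We prove Theorem \ref{thm:sharp}. The generator will be a small bump made of two Cantor staircases, so that $W$ depends on few symbols of a typical point.

We may assume that $\lambda$ is piecewise constant. Indeed, $\varphi W$ is the Weierstrass-type function with weight $\lambda\varphi/(\varphi\circ\tau)$ and generator $\varphi g$. This change preserves \eqref{eq:dist}, $s$, $\nu_{\tau,\lambda}$ and the regularity classes, and it is bi-Lipschitz on the graph.

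\subsection{Construction of the generator}

\begin{lemma}\label{lem:sigma}
Suppose that $\nu$ is singular or that $\omega$ is not Osgood. Then there is a probability measure $\sigma$ on $[0,1]$, with $\sigma(J)\le C\omega(|J|)$ for all intervals $J$, such that the numbers
\[
p_n:=\sum\{\nu(I_w):|w|=n,\ \sigma(I_w)>0\}
\]
are summable. They decay exponentially if $\nu$ is singular or $\omega(t)=t^\beta$.
\end{lemma}

\begin{proof}
Let $\nu$ be singular, with potential $\phi$. For Lebesgue-a.e.\ $x$,
\[
\frac1n\log\frac{\nu(I_{[x]_n})}{|I_{[x]_n}|}\longrightarrow\int\phi\,d\nu_0-P(\phi)+h_{\nu_0}.
\]
The limit is negative, by uniqueness of the equilibrium state. So there is a set of positive Lebesgue measure on which $\nu(I_{[x]_n})\le Ce^{-cn}|I_{[x]_n}|$ for all $n$. Let $\sigma$ be normalised Lebesgue measure on this set. Then $\sigma(J)\le C|J|$ and $p_n\le Ce^{-cn}$.

Now let $\nu=\nu_0$. Define $t_j$ by $\omega(t_j)=2^{-j}\omega(1)$, so that $t_{j+1}\le t_j/2$. Let $\sigma$ be the natural measure on the central Cantor set whose $j$-th stage consists of $2^j$ intervals of length $t_j$. Then $\sigma(J)\le C\omega(|J|)$, and the $t$-neighbourhood of the set has length at most $Ct/\omega(t)$. So $p_n\le Ca^n/\omega(a^n)$ with $a:=1/\min\tau'$. Both assertions follow.
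\end{proof}

Let $u$ be a word of large length $k$ whose first symbol is $1$. Define
\[
g(x):=\begin{cases}\sigma[0,\tau^{k+1}x],&x\in I_{u0},\\ 1-\sigma[0,\tau^{k+1}x],&x\in I_{u1},\\ 0,&\text{otherwise.}\end{cases}
\]
Then $g\in C^\omega[0,1]$ and $g(0)=g(1)=0$. Each term $\lambda^n\cdot g\circ\tau^n$ vanishes at the ends of the cylinders of generation $n$, so $W$ is continuous on $[0,1]$. Since $g=0$ on $I_0$, the past $\xi=\dots00$ has $q_\xi=W$, and $W\not\equiv0$ because $g\not\equiv0$. By Proposition \ref{prop:red}, $W$ is irreducible.

Put $T:=0$ off $I_u$. For $x\in I_u$ let $T(x)\le\infty$ be the least $n>k$ such that $g$ is constant on $I_{[x]_n}$. Then
\begin{equation}\label{eq:tail}
\nu\{T>n\}\le\nu(I_u)\quad(n\ge0),\qquad\nu\{T>n\}\le C\nu(I_u)\,p_{n-k-1}\quad(n>k),
\end{equation}
with $C$ independent of $u$. For $\varepsilon\in(0,1)$ put
\[
\mathcal A_n(x):=\bigcup_{0\le j<n}\{j+1,\dots,j+T(\tau^jx)\},\qquad X_n:=\{x:\#\mathcal A_n(x)\le\varepsilon n\}.
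\]

\begin{lemma}\label{lem:count}
The set $W(X_n)$ is covered by $Ce^{\vartheta(\varepsilon)n}$ intervals of length $(\max\lambda)^n$. Here $\vartheta(\varepsilon)$ does not depend on $u$, and $\vartheta(\varepsilon)\to0$ as $\varepsilon\to0$.
\end{lemma}

\begin{proof}
For $x\in X_n$ record the set $\mathcal A_n(x)\subset\{1,\dots,2n\}$ and the symbols of $x$ at its positions. Record also how often each symbol occurs in each gap preceding an element of $\mathcal A_n(x)$. This last datum is a list of at most $\ell\varepsilon n$ non-negative integers with sum at most $2n$. By the usual binomial estimates there are at most $Ce^{\vartheta(\varepsilon)n}$ records.

The record determines the times $j<n$ with $\tau^jx\in I_u$, and the values $g(\tau^jx)$ at these times. It also determines $\lambda^j(x)$ at these times, since $\lambda$ is piecewise constant. So it determines $\sum_{j<n}\lambda^j(x)g(\tau^jx)$, which is within $C(\max\lambda)^n$ of $W(x)$.
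\end{proof}

\subsection{Loss of dimension}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(i)]
By \eqref{eq:tail}, $\int T\,d\nu\le C\nu(I_u)(k+1+\sum p_n)$. This is less than $\varepsilon$ for large $k$, because $\nu(I_u)$ decays exponentially. By the ergodic theorem, $\nu$-a.e.\ $x$ lies in $X_n$ for all large $n$.

Let $X:=X(n_0)\cap\bigcap_{n\ge n_0}X_n$, with $X(n_0)$ as in the proof of Proposition \ref{prop:dim}. Then $\nu(X)\to1$ as $n_0\to\infty$, and $\overline{\dim}_BX\le h/\chi_\tau+O(\varepsilon)$. Lemma \ref{lem:count} gives $\overline{\dim}_BW(X)\le\vartheta(\varepsilon)/|\log\max\lambda|$. The graph over $X$ lies in $X\times W(X)$. So the upper pointwise dimension of $\mu$ is a.e.\ at most $h/\chi_\tau+O(\varepsilon+\vartheta(\varepsilon))$, and $\varepsilon$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(ii)]
Take $\nu=\nu_{\tau,\lambda}$. Let $\omega(t)=t$ if $\nu$ is singular, and $\omega(t)=t^\beta$ otherwise. The box dimension is $s$ by Proposition \ref{prop:box}. We choose $\varepsilon$, then $k$, then $\gamma>0$, and show that the graph has zero $(s-\gamma)$-dimensional Hausdorff measure.

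\emph{The graph over $X_n$.} Fix $c_2>0$ such that all cylinders of generation $n':=\lfloor c_2n\rfloor$ have length at least $(\max\lambda)^n$. By Lemma \ref{lem:count}, over each such cylinder $I_w$ the graph of $W|_{X_n}$ is covered by $Ce^{\vartheta(\varepsilon)n}$ squares of side $|I_w|$. For $\gamma\le(s-1)/2$, the sum of the $(s-\gamma)$-th powers of the sides is at most
\[
Ce^{\vartheta(\varepsilon)n}(\min\tau')^{-n'(s-1)/2}.
\]
Fix $\varepsilon$ so small that this tends to $0$.

\emph{The remaining part.} By \eqref{eq:tail} and Lemma \ref{lem:sigma}, $\nu\{T\ge l\}\le Ce^{-2c_3l}$ for $l>k$, where $C$ and $c_3>0$ do not depend on $u$. Let $n>k$ and $x\notin X_n$. The intervals $\{j+1,\dots,j+\min(T(\tau^jx),n)\}$, $j<n$, cover more than $\varepsilon n$ positions. So a disjoint subfamily has total length greater than $\varepsilon n/3$.

Thus $x$ lies in the set $E_n$ of points for which there are disjoint intervals $\{j_i+1,\dots,j_i+l_i\}$ with
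\[
0\le j_i<n,\qquad k<l_i\le n,\qquad T(\tau^{j_i}x)\ge l_i,\qquad\sum l_i>\varepsilon n/3 .
\]
The event $T\circ\tau^{j_i}\ge l_i$ depends only on the symbols in the $i$-th interval. So $E_n$ is a union of cylinders of generation $2n$. By the Gibbs property, a given family of intervals occurs with probability at most $\prod_iCe^{-2c_3l_i}$. Summing over all families gives
\[
\nu(E_n)\le e^{-c_3\varepsilon n/3}\Big(1+C\sum_{l>k}e^{-c_3l}\Big)^n\le e^{-c_3\varepsilon n/4},
\]
once $k$ is large. Over each cylinder $I_w\subset E_n$ of generation $2n$, cover the graph by $C\Lambda_w/|I_w|$ squares of side $|I_w|$. Since $\nu(I_w)\asymp|I_w|^{s-1}\Lambda_w$, the sum of the $(s-\gamma)$-th powers of the sides is at most $C(\max\tau')^{2n\gamma}\nu(E_n)$. This tends to $0$ for small $\gamma$. Hence $\dim_H\graph W\le s-\gamma$.
\end{proof}

\end{document}
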